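# Chow motives for newforms and the Brown–Fonseca conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every linear relation among Hecke operators on cusp forms holds modulo rational equivalence on the Kuga–Sato variety, in every weight at least 3 and every level. Hence Scholl's motive of a newform is a Chow motive, and the conjecture to which Brown and Fonseca reduced their motivic proof of the Gross–Zagier algebraicity conjecture is true. We deduce this from a Chow-valued modularity theorem for special divisors with coefficients on Shimura varieties of abelian surfaces.

## 1. Introduction

All Chow groups have rational coefficients. Let $N\ge3$ and $k\ge1$. Let $W$ be the $k$-fold fibre power of the universal elliptic curve of full level $N$, and let $\overline W$ be Deligne's smooth compactification.

Scholl [Sc] constructed a Chow motive $\mathcal W=(\overline W,\varepsilon)$ over $\mathbb Q$ whose realization is the parabolic cohomology of weight $k+2$. To split off a single newform he had to pass to homological equivalence [Sc, Remark 1.2.6]. The obstacle is that relations among Hecke operators were not known to hold in the Chow group. Brown and Fonseca [BF, Conjecture 1] isolated the same statement as the missing step in a motivic proof of the Gross–Zagier conjecture on higher Green's functions.

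**Theorem A.** *A $\mathbb Q$-linear combination of Hecke correspondences that annihilates the cusp forms of weight $k+2$ and level $N$ is zero in $\operatorname{End}(\mathcal W)$. All double cosets are allowed, including those at primes dividing $N$.*

**Corollary.**

1. *For every newform $f$ of weight at least 3, of any level and character, Scholl's motive $M(f)$ is a Chow motive with coefficients in $\mathbb Q(f)$. Each $T_n$ acts on it as the scalar $a_n(f)$.*
2. *If a congruence subgroup has no cusp forms of weight $k+2$, then its cusp form motive is zero.*
3. *Conjecture 1 of [BF] holds for all $n\ge2$: a combination of Hecke operators that kills $S_{n+1}(\mathrm{SL}_2(\mathbb Z))$ is zero on the alternating part of the motive of $\overline{\mathcal M}_{1,n}$.*

By (3), Theorem 1.5 of [BF] applies to every Hecke relation in every weight. Their extensions of symmetric powers of elliptic curves are therefore motivic, and at CM points they yield Kummer extensions.

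Theorem A is deduced from Theorem B, stated in §2. That theorem says that special divisors with coefficients in harmonic tensors are the Fourier coefficients of a Chow-valued cusp form. It applies to Siegel threefolds, Hilbert modular surfaces, products of modular curves, and modular and Shimura curves over $\mathbb Q$. We do not prove that $\mathcal W$ is finite-dimensional in Kimura's sense.

**Previous results.** Brown and Fonseca proved their conjecture for $n=3$. The cases $n\le10$ follow from the Chow–Künneth generation property of $\overline{\mathcal M}_{1,n}$ [CL, §5.2]. The Gross–Zagier algebraicity statement itself was proved analytically by Li and by Bruinier–Li–Yang [Li, BLY]. Mellit and Doran–Kerr [Me, DK] gave cycle-theoretic proofs of cases in weight 4. Modularity of special divisors is due to Borcherds [Bo] in Chow groups with trivial coefficients, and to Funke–Millson [FM] in cohomology with coefficients.

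The closest work is Du's preprint [Du]. It proves Chow-valued modularity of Heegner cycles of level $\Gamma_0(N)$, so that case of Theorem B is his. He uses relations among isogeny graphs that hold modulo classes supported over finitely many pairs of base points. Such error terms are nilpotent correspondences and do not affect Heegner cycles. Theorem A gives exact vanishing, for the full Hecke algebra.

**Method.** We apply virtual localization to a Quot scheme of rank two subsheaves on a family of blown-up abelian surfaces. This technique goes back to Mochizuki [Mo] and Marian–Oprea–Pandharipande [MOP]. Combined with the recursion of [EGL] in Chow groups, it also underlies the proof of Bloch's conjecture announced by OpenAI in October 2026, as described in [X]. We use no result of that work or of [Du].

Our surfaces have $p_g=1$, and only fixed loci over special divisors contribute. Blowing up five points lets us reduce their contributions to a sum of Donaldson wall-crossing terms between two isotropic classes, as studied by Göttsche–Zagier [GZ]. The formula of Göttsche–Nakajima–Yoshioka [GNY] converts the vanishing of this sum into modularity.

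## 2. Special cycles with coefficients

We use the following standard facts [DM] about an abelian scheme $p:A\to S$ of relative dimension 2 over a smooth quasi-projective base.

- $CH^*(A)$ is the direct sum of the subspaces of *weight* $j=0,\dots,4$, on which $[n]^*=n^j$. Weights add under products, and $p_*$ kills all weights except 4. The zero section $[0]$ has weight 4.
- Torsion translations act trivially. Classes of positive weight restrict to zero on torsion sections.
- The diagonal is $\sum_j\pi^{(j)}$, where $\pi^{(j)}$ has weights $(j,4-j)$ in the two variables. It acts as the projector onto weight $j$.
- The Poincaré class $\wp$ has weight 1 in each variable, and $p_*\wp^4=24[0]$ on the dual $\hat A$. Every section of $NS(A/S)_{\mathbb Q}$ is represented by a unique divisor class of weight 2, which we denote by the same letter.

Until §8 we work over $\mathbb C$. Let $A\to B$ be a projective abelian scheme of relative dimension 2, with $B$ smooth, connected and quasi-projective. Let $\mathsf N\subset R^2p_*\mathbb Z$ be a constant primitive lattice of divisor classes containing an ample class $H$.

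Put $\mathsf T=\mathsf N^\perp$, with quadratic form $Q(v)=-v^2/2$ and associated bilinear form $(\,,)$. Its signature is $(d,2)$, and the group $\mathsf G=\mathsf T^\vee/\mathsf T$ is constant. **We assume that $d\geq 1$ and that the period map from $B$ to the $d$-dimensional period domain of $\mathsf T$ is a local isomorphism.**

For $m>0$ and $\gamma\in\mathsf G$, let $B(m,\gamma)$ parametrize pairs $(b,v)$, where $v\in\gamma+\mathsf T_b$ has type $(1,1)$ and $Q(v)=m$. It is finite and unramified over $B$. By the assumption it is smooth of dimension $d-1$, with normal bundle $R^2p_*\mathcal O$.

Let $A^k$ be the fibre power over $B$. A subscript $i$ denotes pullback from the $i$-th factor. Define
$$Z_k(m,\gamma)\in CH^{k+1}(A^k)$$
as the pushforward of $v_1\cdots v_k$ from $A^k\times_BB(m,\gamma)$.

Call a linear map $\lambda:CH^{k+1}(A^k)\to\mathbb C$ *harmonic* if it kills

- classes of weight different from 2 in some variable,
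- multiples of $\nu_i$ for $\nu\in\mathsf N$, and
- multiples of the diagonals $\Delta_{ij}$.

In the cohomology of a fibre, the corresponding quotient is the space of traceless tensors in $\mathsf T_{\mathbb Q}^{\otimes k}$. Write $e(x)=e^{2\pi ix}$ and $q=e(\tau)$.

**Theorem B.** *Let $k\ge1$ and let $\lambda$ be harmonic. The series $F_\gamma=\sum_{m>0}\lambda(Z_k(m,\gamma))q^m$ converge on the upper half-plane $\mathbb H$, and*
$$F_\gamma(-1/\tau)=\tau^{k+2}(\tau/i)^{d/2-1}\,|\mathsf G|^{-1/2}\sum_{\gamma'}e(-(\gamma,\gamma'))F_{\gamma'}(\tau).$$
*Thus $(F_\gamma)$ is a cusp form of weight $k+1+d/2$ for the Weil representation of $\mathsf T$.*

The proof occupies §§3–6.

## 3. Integrals over Hilbert schemes

In this section $p:X\to S$ is any smooth projective family of surfaces, possibly with disconnected fibres, over a smooth connected quasi-projective base. We write $p$ also for its base changes. For $\mathbf n=(n_1,n_2)$, put $X^{[\mathbf n]}=X^{[n_1]}\times_SX^{[n_2]}$, with universal ideal sheaves $\mathcal I_1,\mathcal I_2$.

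Fix some classes in $CH^*(X)$, including the Chern classes $c_1,c_2$ of $T_{X/S}$. A *$\kappa$-class* is $p_*$ of a monomial in the fixed classes. A *tautological class* on $X^{[\mathbf n]}$ is a polynomial in the pushforwards $p_*$ of monomials in the fixed classes and the $\mathrm{ch}_j(\mathcal I_i)$.

**Lemma 1.** *The pushforward to $S$ of a tautological class is a polynomial in $\kappa$-classes. The polynomial depends only on $\mathbf n$ and on the given expression. It preserves degrees of homogeneity in the fixed classes other than $c_1,c_2$.*

*Proof.* This is the recursion of [EGL, §§1–3]. Our class is pushed forward from $X^{[\mathbf n]}\times_SX^m$, where it is a polynomial in the fixed classes, the $\mathrm{ch}_j(\mathcal I_i)$ and diagonals. We lower $n_1$ or $n_2$ by one at the cost of raising $m$.

The nested Hilbert scheme $X^{[n-1,n]}$ is generically finite of degree $n$ over $X^{[n]}$. It equals $\mathbb P(\mathcal I)$ over $X^{[n-1]}\times_SX$, where $\mathcal I$ is the universal ideal. On it, the two universal ideals differ in K-theory by $\mathcal O(1)\otimes\mathcal O_\Delta$, and $\mathrm{ch}\,\mathcal O_\Delta=\Delta\cdot\mathrm{td}^{-1}$.

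A two-term locally free resolution of $\mathcal I$ exhibits $\mathbb P(\mathcal I)$ as a zero locus in a projective bundle. It has the expected codimension, because this holds on fibres. Hence $c_1(\mathcal O(1))^j$ pushes forward to $(-1)^jc_j(-\mathcal I)$ in the Chow group. This gives the reduction step.

When $\mathbf n=0$, the self-intersection formula for the diagonal turns each monomial into a product of $\kappa$-classes. ∎

For a perfect complex $C$, put $\operatorname{eu}(C;x)=\sum_jc_j(C)x^{\operatorname{rk}C-j}$. Let $M_1,M_2$ be line bundles on $X$ and let $a$ be a variable. Define
$$\mathcal S_i=\mathcal I_i\otimes M_i,\qquad \ell=\tfrac12c_1(M_1\otimes M_2^{-1}),$$
$$\delta=(a+\ell)^2+\mathrm{ch}_2(\mathcal I_1)+\mathrm{ch}_2(\mathcal I_2),\qquad \mu(\alpha)=p_*(\delta\alpha),$$
$$\mathcal V=\operatorname{eu}(R\mathcal Hom_p(\mathcal S_2,\mathcal S_1);2a)\,\operatorname{eu}(R\mathcal Hom_p(\mathcal S_1,\mathcal S_2);-2a).$$
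Here $\alpha$ is a linear combination of classes on $X$ with formal coefficients. Let $\mathbf Z(\alpha)$ be the sum over $\mathbf n$ of the pushforwards of $\mathcal V e^{\mu(\alpha)}$ to $S$. Its coefficients are Laurent series in $a^{-1}$.

**Lemma 2.** *There is a universal power series $\Phi$ with coefficients in $\mathbb Q((a^{-1}))$ such that*
$$\mathbf Z(\alpha)=(2a)^{\chi(M_2,M_1)}(-2a)^{\chi(M_1,M_2)}\exp p_*\Phi(\ell,\alpha,c_1,c_2).$$

*Proof.* Divide $\mathbf Z$ by the displayed prefactor and take the logarithm. By Grothendieck–Riemann–Roch and Lemma 1, each coefficient is a universal polynomial $f(\kappa)$ in $\kappa$-classes. The series $\mathbf Z$ is multiplicative under disjoint unions. Taking $m$ copies of $X$ gives $f(m\kappa)=mf(\kappa)$ for all $m\ge1$. So $f(\kappa)$ equals the value of the linear part of $f$. ∎

Put
$$\theta_2=\sum_{n\in\mathbb Z} q^{(n+1/2)^2/2},\qquad\theta_3=\sum_{n\in\mathbb Z} q^{n^2/2},\qquad\theta_4=\sum_{n\in\mathbb Z}(-1)^nq^{n^2/2},$$
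and let $\mathrm E_2=1-24q-\cdots$ be the Eisenstein series. Define
$$a=\frac{2\mathrm E_2+\theta_2^4+\theta_3^4}{3\theta_2\theta_3},\quad u=\frac{\theta_2^4+\theta_3^4}{\theta_2^2\theta_3^2},\quad h=\frac{du}{da}=\frac2{\theta_2\theta_3},\quad g=\frac{h^2\mathrm E_2}{24}-\frac u6.$$
The first formula identifies $\mathbb Q((a^{-1}))$ with $\mathbb Q((q^{1/8}))$.

**Theorem** (Göttsche–Nakajima–Yoshioka [GNY, §§4–5, Corollary 5.7]). *If $S$ is a point and $z$ is a divisor class, then*
$$\mathbf Z(z+w\,\mathrm{pt})=(-1)^{\chi(M_1,M_2)}\,h^{2\chi(\mathcal O_X)}\,\theta_4^{\operatorname{sign}X}\,q^{-\ell^2/2}\exp(wu+h\,\ell\cdot z+g\,z^2).\tag{1}$$

This is their series $\delta^X_{\xi,t}$ before the residue is taken. We have set $\xi=2\ell$, $t=-2a$ and $\Lambda^2=-1$, removed an overall power of $\Lambda$, and changed the sign of $\mu$.

As a check on the normalization, the terms with $n_1+n_2=1$, divided by the term $\mathbf n=0$, sum to $-2\int_X e^{-\alpha}/((2a+2\ell)^2-K_X^2)$. This agrees with (1), since $u=a^2+1/(2a^2)+\cdots$, $g=-1/(4a^2)+\cdots$ and $q^{1/2}=(2a)^{-4}-24(2a)^{-8}+\cdots$.

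Formula (1) determines the coefficients in $\Phi$ of the eight monomials
$$\ell^2,\quad\ell c_1,\quad c_1^2,\quad c_2,\quad\alpha,\quad\alpha\ell,\quad\alpha^2,\quad\alpha c_1.\tag{2}$$
The last four coefficients are $u,h,g,0$.

## 4. The blown-up family

Return to §2 and fix a harmonic $\lambda$. We may replace $B$ by a finite étale cover, composing $\lambda$ with pushforward. So assume that $A[2]$ is constant and that $\mathsf N$ lifts to a group of symmetric line bundles trivialized along the zero section.

Let $X\to A$ be the blow-up of five nonzero 2-torsion sections, with exceptional divisors $E_1,\dots,E_5$. On the fibres, the canonical class is $K=\sum E_j$, and
$$\chi(\mathcal O)=0,\qquad K^2=\operatorname{sign}X_b=-5,\qquad K\cdot H=0.$$
We regard elements of $\mathsf N_X=\mathsf N\oplus\bigoplus\mathbb ZE_j$ as line bundles on $X$.

By Lagrange's theorem, write $H^2-1=m_1^2+\dots+m_4^2$. Put
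$$H_0=H-\sum_{j\le4}m_jE_j,\qquad E=E_5.$$
Then $H_0^2=1$, $E^2=-1$ and $H_0\cdot E=0$.

Let $\mathsf K$ be the orthogonal complement of $H_0,E$ in $\mathsf N_X$. It is negative definite of rank $7-d$. The lattices $\mathsf K$ and $\mathsf T$ are mutual orthogonal complements in the unimodular lattice $\langle H_0,E\rangle^\perp$. This identifies $\mathsf K^\vee/\mathsf K$ with $\mathsf G$, reversing the sign of the discriminant bilinear form.

Let $P$ be a component of $\operatorname{Pic}_{X/B}$. Let $M_1$ be its universal bundle, trivialized along the zero section, and put $M_2=\mathcal O(E)\otimes M_1^{-1}$. The class of $\ell$ in the cohomology of a fibre is
$$\xi=xH_0+yE+\kappa+v,\qquad x\in\mathbb Z,\quad y\in\tfrac12+\mathbb Z,$$
where $\kappa\in\mathsf K^\vee$ and $v\in\mathsf T^\vee$ have the same class $\gamma\in\mathsf G$. The scheme $P$ is a torsor under $\hat A$ over a base $B_P$. This base is $B$ if $v=0$, and a component of $B(Q(v),\gamma)$ otherwise.

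Since $\chi(M_1,M_2)=2\xi^2+\xi\cdot K$ and $K$ is a characteristic vector,
$$(-1)^{\chi(M_1,M_2)}=-(-1)^{x+y-1/2}(-1)^{(\kappa+v)^2}.\tag{3}$$

Number the factors of $A^{k+1}$ from $0$ to $k$. Let $\pi_i^{(j)}$ be the pullback of $\pi^{(j)}$ with first variable in the $i$-th factor and second variable in $X$. For formal variables $z\in\mathsf K_{\mathbb C}$ and $w$, put
$$\Omega=\tfrac1{24}\,\mu(\pi_0^{(1)})^4\,\mu(\pi_1^{(2)})\cdots\mu(\pi_k^{(2)})\,\exp\mu(z+w[0]).\tag{4}$$
This is a class on $A^{k+1}\times_BP\times_BX^{[\mathbf n]}$. Its first factor serves to cut $P$ down to a section over $B_P$.

Let $\mathcal R$ be the ring generated by $CH^*(P)$ and the tautological classes on $P\times_BX^{[\mathbf n]}$ built from $\ell,\mathsf N_X,c_1,c_2$. For $\rho\in\mathcal R$, push $\rho\Omega$ forward to the factors $1,\dots,k$, take the part of codimension $k+1$, and apply $\lambda$. Denote the result by $\langle\rho\rangle_{P,\mathbf n}$.

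**Lemma 3.** *(a) We have $\langle\rho\rangle_{P,\mathbf n}=0$ if $v=0$, or if $\rho\in CH^{>0}(P)\mathcal R$. The analogous bracket also vanishes when $P$ is replaced by the section of $\operatorname{Pic}_{X/B}$ given by an element of $\mathsf N_X$.*

*(b) Suppose $v\ne0$, and let $Z_P$ be the pushforward of $v_1\cdots v_k$ from $A^k\times_BB_P$. Then*
$$\sum_{\mathbf n}\langle\mathcal V\rangle_{P,\mathbf n}=(-1)^{\chi(M_1,M_2)}h^{k+4}\theta_4^{-5}q^{-\xi^2/2}e^{wu+h\,\kappa\cdot z+gz^2}\lambda(Z_P).$$

*Proof.* The symmetric line bundles in $P$ form a finite étale cover of $B_P$. After pulling back to this cover, and dividing by its degree at the end, we may assume that $P=\hat A\times_BB_P$. Then
$$\ell=\wp+v+\nu+(\text{exceptional divisors}),\qquad\nu\in\mathsf N_{\mathbb Q}.$$

Apply Lemma 1 over $A^{k+1}\times_BP$. We list the possible $\kappa$-classes. The classes $c_1,c_2$ are sums of classes from $B$ and classes supported on the exceptional divisors. An exceptional class times a class of positive weight is zero. A class pulled back from $A$ has zero pushforward unless its weight in the variable of $X$ is 4. In that variable, $\pi_0^{(1)}$ has weight 3 and $\pi_i^{(2)}$ has weight 2. So, up to factors from $CH^*(B)$:

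- a $\kappa$-class containing $\pi_0^{(1)}$ is linear in it, contains no $\pi_i^{(2)}$, and equals $\wp_0$;
- a $\kappa$-class containing $\pi_i^{(2)}$ is a combination of $v_i$, $\nu'_i$ with $\nu'\in\mathsf N$, and $\wp_i^2$, or else it also contains $\pi_j^{(2)}$ and equals $\pi_{ij}^{(2)}$;
- every other $\kappa$-class comes from $P$.

The pushforward of $\rho\Omega$ is therefore divisible by $\wp_0^4/24$. If $P$ is replaced by a section in $\mathsf N_X$, there is no class $\wp$, and the pushforward vanishes. Otherwise, integration over the factor $0$ turns $\wp_0^4/24$ into the zero section of $P$. We may thus set $\wp=0$ in all remaining factors and work on $A^k\times_BB_P$.

Each term is now a class from $B_P$ times a product of factors $v_i,\nu'_i,\pi_{ij}^{(2)}$, in which every index occurs exactly once. This product has codimension $k$. Since $\lambda$ is harmonic, only $v_1\cdots v_k$ can contribute. If $v=0$, nothing contributes. If $v\neq0$, then $B_P$ has codimension one over $B$, so classes in $CH^{>0}(B_P)$ contribute only in codimension greater than $k+1$. This proves (a).

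For (b), apply Lemma 2 to
$$\alpha=x_0\pi_0^{(1)}+\sum_{i\geq1} x_i\pi_i^{(2)}+z+w[0],$$
and take the coefficient of $x_0^4x_1\cdots x_k$. After the reductions just made, only the monomials (2) contribute. The variables $x_i$ contribute through $\exp h(x_0\wp_0+\sum x_iv_i)$, which gives $h^{k+4}Z_P$. The remaining factor is (1). ∎

## 5. The relation

Write $\operatorname{Res}_a$ for the coefficient of $a^{-1}$.

**Proposition 4.** *Summing over the components $P$ with $v\neq0$ and $|x|<y$, we have*
$$\sum_P\sum_{\mathbf n}\operatorname{Res}_a\langle\mathcal V\rangle_{P,\mathbf n}=0.$$

*Proof.* Fix $c\in\frac14+\mathbb Z$. We show that the terms with $n_1+n_2-\xi^2=c$ sum to zero. There are finitely many such terms, because
$$-\xi^2=(y-x)(y+x)-\kappa^2+2Q(v)$$
and $y\pm x\ge\frac12$.

**Step 1: two line bundles.** Put $\phi_1=H_0+E$ and $\phi_2=H_0-E$. These classes are isotropic, and
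$$\phi_j\cdot H>0,\qquad\phi_j\cdot H_0=1,\qquad\xi\cdot\phi_1=x-y,\qquad\xi\cdot\phi_2=x+y.$$
The number $K\cdot\phi_j$ is even and $E\cdot\phi_j$ is odd. So there are integers $b_j$ such that, for every integer $r$,
$$L_j=b_jH_0+r\phi_j\quad\text{and}\quad\Lambda_j=L_j-\tfrac12(E+K)\quad\text{satisfy}\quad\Lambda_j\cdot\phi_j=\tfrac12.$$
We take $r$ large compared with $c$.

Put $\xi_1=\xi$ and $\xi_2=-\xi$. Riemann–Roch gives
$$\chi(L_j-M_i)=\tfrac12(\Lambda_j-\xi_i)^2+\tfrac58.$$
By the Hodge index theorem, a $(1,1)$-class with positive square and positive $H$-degree pairs positively with $\phi_j$. Since $\chi$ is an integer and $5/8<1$, we obtain
$$(L_j-M_i)\cdot H>0\ \text{ and }\ \xi_i\cdot\phi_j\ge\tfrac12\quad\Longrightarrow\quad\chi(L_j-M_i)\le0.\tag{5}$$

**Step 2: the Quot scheme.** Let $V=L_1\oplus L_2$. Let $\mathcal Q$ be the projective $B$-scheme of rank two subsheaves $\mathcal S\subset V_b$ with $\det\mathcal S=\mathcal O(E)$ and $c_2-c_1^2/4=c$.

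The derived Quot scheme has a determinant map to the rigidified derived Picard scheme, whose differential is given by the trace [STV]. Its fibre over $\mathcal O(E)$ is a derived enhancement of $\mathcal Q$. The relative tangent complex is the fibre of
$$R\mathcal Hom_p(\mathcal S,V/\mathcal S)\longrightarrow(\tau_{\ge1}Rp_*\mathcal O)[1].$$

We check that it has cohomology only in degrees 0 and 1. First, $\operatorname{Ext}^2(\mathcal S,V/\mathcal S)$ is dual to $\operatorname{Hom}(V/\mathcal S,\mathcal S\otimes K)$. This vanishes because $V/\mathcal S$ is torsion.

Second, $\operatorname{Ext}^1(\mathcal S,V/\mathcal S)\to H^2(\mathcal O)$ is surjective. Otherwise, by Serre duality, multiplication by a nonzero 2-form $\mathcal S\to\mathcal S\otimes K$ would extend to $V$. Taking determinants would make $E+2K-L_1-L_2$ effective, but this class has negative $H$-degree.

Thus $\mathcal Q$ has a perfect obstruction theory, with relative virtual tangent class
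$$T^{\rm vir}=R\mathcal Hom_p(\mathcal S,V)-R\mathcal Hom_p(\mathcal S,\mathcal S)+Rp_*\mathcal O-\mathcal O.$$
It is equivariant for the action of $\mathbb G_m$ that gives $L_1,L_2$ the weights $t_1=t$ and $t_2=0$.

Define $\Omega$ on $A^{k+1}\times_B\mathcal Q$ by (4), using the equivariant class $\delta=c_1(\mathcal S)^2/4-c_2(\mathcal S)$. Put $s_j=t_j-\frac12c_1(\mathcal S)|_0$, where $|_0$ is restriction to the zero section. The integers
$$\chi_j=\chi(\mathcal S,L_j)=\Lambda_j^2+\tfrac54-c$$
are positive for large $r$. Hence the pushforward to $A^k$ of
$$s_1^{\chi_1-1}s_2^{\chi_2-1}\,\Omega\cap[A^{k+1}\times_B\mathcal Q]^{\rm vir}\tag{6}$$
has no negative powers of $t$. We compute its coefficient of $t^{-1}$ by virtual localization [GP].

**Step 3: the fixed loci.** A fixed subsheaf is a direct sum of rank one subsheaves of $L_1$ and $L_2$. A flat family of rank one torsion-free sheaves embeds in its determinant with flat finite cokernel. So the fixed scheme is a disjoint union of schemes over the various $P\times_BX^{[\mathbf n]}$ with $n_1+n_2-\xi^2=c$. Each parametrizes a pair of lines, one in each $\operatorname{Hom}(\mathcal S_i,L_i)$.

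Put $C_{ij}=R\mathcal Hom_p(\mathcal S_i,L_j)$. We have $T_{X^{[n_i]}/B}=Rp_*\mathcal O-R\mathcal Hom_p(\mathcal I_i,\mathcal I_i)$ in K-theory. So the fixed part of $T^{\rm vir}$ is
$$T_{X^{[\mathbf n]}/B}+\sum_i\bigl(C_{ii}\otimes\mathcal O_i(1)-\mathcal O\bigr)+R^1p_*\mathcal O-R^2p_*\mathcal O.\tag{7}$$
By Siebert's formula [Si, Theorem 4.6], the virtual class of a quasi-projective scheme depends only on the scheme and on the K-theory class of its virtual tangent complex. There are three cases.

*Case (i): $v\ne0$.* Both degrees $(L_i-M_i)\cdot H$ are positive, since an effective divisor of degree zero is exceptional. Hence $\operatorname{Ext}^2(\mathcal S_i,L_i)=0$, and $C_{ii}$ is represented by vector bundles $C_i^0\to C_i^1$.

The fixed scheme is the common zero locus of the maps $\mathcal O_i(-1)\to C_i^1$ in the product of the projective bundles of lines in $C_i^0$. Since $T_P-T_B=R^1p_*\mathcal O-R^2p_*\mathcal O$, this presentation has virtual tangent class (7). So the virtual class is the localized Euler class. Put $\eta_i=c_1(\mathcal O_i(1))$. Integration along the $i$-th projective bundle sends $f(\eta_i)$ to
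$$\operatorname{Res}_{\eta_i=0}\frac{f(\eta_i)}{\operatorname{eu}(C_{ii};\eta_i)}.$$
This formula holds whenever the two degrees are positive, even if the zero locus is empty.

*Case (ii): $v=0$ and both degrees are positive.* The same presentation applies. Now $T_P-T_B=R^1p_*\mathcal O$, so the virtual class acquires the extra factor $c_1(R^2p_*\mathcal O)$.

*Case (iii): one degree is zero,* say for $i=1$. Then $L_1-M_1$ is an effective exceptional divisor $D$. Since $H^0(\mathcal O_D(D))=0$ on fibres, it is infinitesimally rigid. The corresponding part of the Quot scheme of $L_1$ is therefore $X^{[n_1]}$, which is smooth over $B$. Its obstruction sheaf is a vector bundle of class $Rp_*\mathcal O-C_{11}$. The other degree is positive. By (7), the virtual class is the Euler class of this bundle times the localized Euler class for $i=2$.

In cases (ii) and (iii), integration along the projective bundles leaves coefficients of $\Omega$ multiplied by classes in $\mathcal R$. By Lemma 3(a), $\lambda$ kills these contributions.

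**Step 4: residues.** In case (i), the universal subsheaf is the sum of the $\mathcal S_i$, twisted by lines with equivariant classes $t_i-\eta_i$. Put $2a=t-\eta_1+\eta_2$. Then $\delta$ restricts to the class $\delta$ of §3, and
$$s_1=a+\eta_1,\qquad s_2=-a+\eta_2.$$
The inverse Euler class of the virtual normal bundle is
$$\frac{\mathcal V}{\operatorname{eu}(C_{21};s_1+a)\operatorname{eu}(C_{12};s_2-a)}.$$

By Taylor's formula, translating $t$ by $\eta_1-\eta_2$ does not change the coefficient of $t^{-1}$. So we may use $a$ in place of $t$. The vanishing of that coefficient in (6) becomes
$$\sum_{P,\mathbf n}\operatorname{Res}_a\langle\mathcal V R_1R_2\rangle_{P,\mathbf n}=0.\tag{8}$$
The sum is over pairs with $v\ne0$, with $n_1+n_2-\xi^2=c$, and with both degrees $(L_i-M_i)\cdot H$ positive. The factors are
$$R_1=\operatorname{Res}_{s=a}\omega_1,\quad R_2=\operatorname{Res}_{s=-a}\omega_2,\quad\omega_j=\frac{s^{\chi_j-1}\,ds}{\operatorname{eu}(C_{1j};s-a)\operatorname{eu}(C_{2j};s+a)}.$$
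The form $\omega_j$ has finite poles only at $\pm a$, and it behaves as $ds/s$ at infinity. So its residues at $\pm a$ sum to 1.

By Lemma 3(a), we may compute modulo $CH^{>0}(P)\mathcal R$. In K-theory, $C_{ij}=Rp_*(L_j\otimes M_i^{-1})-\mathcal U_{ij}$, where $\mathcal U_{ij}=\mathcal Ext_p^2(M_i/\mathcal S_i,L_j)$ is a vector bundle. Therefore
$$\operatorname{eu}(C_{ij};s)^{-1}\equiv s^{-\chi(L_j-M_i)}\operatorname{eu}(\mathcal U_{ij};s).$$
This is a polynomial in $s$ when $\chi(L_j-M_i)\le0$. We now apply (5).

- If $x-y>0$, then (5) with $i=j=1$ gives $R_1\equiv0$.
- If $x+y<0$, then (5) with $i=j=2$ gives $R_2\equiv0$.
- The remaining pairs have $|x|<y$. They lie in a finite set independent of $r$. For large $r$, all four degrees $(L_j-M_i)\cdot H$ are positive on this whole set. Then (5) with $i\ne j$ shows that $\omega_1$ has no pole at $-a$ and $\omega_2$ has no pole at $a$. So $R_1\equiv R_2\equiv1$.

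Thus (8) is the required identity. ∎

## 6. Proof of Theorem B

For $z\in\mathsf K_{\mathbb C}$, define
$$\psi_\gamma(\tau,z)=\theta_3^{-5}\,e^{\mathrm E_2z^2/24}\sum_{\kappa\in\gamma+\mathsf K}q^{-\kappa^2/2}e^{\kappa\cdot z},\qquad G=\sum_\gamma\psi_\gamma F_\gamma.$$
Let $G_l$ be the part of $G$ of degree $l$ in $z$. It is a formal power series in $q^{1/2}$, because $(\kappa+v)^2$ is an integer. The substitution $\tau\mapsto\tau+1$ replaces $\theta_3$ by $\theta_4$ and inserts the sign $(-1)^{(\kappa+v)^2}$. Since $F_{-\gamma}=(-1)^kF_\gamma$, we have $G_l=0$ unless $k+l$ is even.

Insert Lemma 3(b) and (3) in Proposition 4. The sum over $x,y$ factors out. The substitution $n=4(y^2-x^2)$, $j=2(y+x)$ and Jacobi's two-square theorem give
$$\sum_{|x|<y}(-1)^{x+y-1/2}q^{(y^2-x^2)/2}=\sum_{n\equiv1\,(4)}q^{n/8}\sum_{j\mid n}(-1)^{(j-1)/2}=\tfrac12\theta_2\theta_3=h^{-1}.$$
Use $da=du/h$, and absorb the factor $e^{-uz^2/6}$ by shifting $w$. We obtain
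$$\operatorname{Res}\ u^j\,h^{k+2+l}\,G_l(\tau+1,z)\,du=0\qquad\text{for all }j\ge0.$$

The series $h^{k+2+l}G_l(\tau+1,z)$ has coefficients in $\mathbb C((q^{1/4}))=\mathbb C((u^{-1}))$. The last display says that it is a polynomial in $u$.

Both $u$ and $h^2$ equal $q^{-1/4}$ times a unit of $\mathbb C[[q^{1/2}]]$. So only powers $u^j$ with $(k+2+l)/2-j$ even and nonnegative can occur. It follows that $G_l(\tau+1,z)$ is a polynomial of weight $k+2+l$ in
$$u/h^2=\tfrac14(\theta_2^4+\theta_3^4)\quad\text{and}\quad h^{-4}=\tfrac1{16}\theta_2^4\theta_3^4,$$
which have weights 2 and 4.

Equivalently, $G_l(\tau,z)$ is such a polynomial in $\theta_4^4-\theta_2^4$ and $\theta_2^4\theta_4^4$. These two forms are invariant under $\tau\mapsto-1/\tau$ in weights 2 and 4. So every $G_l$ converges on $\mathbb H$, and
$$G(-1/\tau,z/\tau)=\tau^{k+2}G(\tau,z)\tag{9}$$
as power series in $z$.

For each $\tau_0\in\mathbb H$, the functions $\psi_\gamma(\tau_0,\cdot)$ are linearly independent, since their Fourier supports are disjoint. So some maximal minor of the matrix of their Taylor coefficients is nonzero at $\tau_0$. Cramer's rule expresses each formal series $F_\gamma$ as a quotient of convergent series whose denominator is nonzero at $\tau_0$. These quotients have the same $q$-expansion for all $\tau_0$. Hence $F_\gamma$ converges on $\mathbb H$.

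Poisson summation for $\mathsf K$, together with $\mathrm E_2(-1/\tau)=\tau^2\mathrm E_2(\tau)+6\tau/(\pi i)$, gives
$$\psi_\gamma(-1/\tau,z/\tau)=(\tau/i)^{1-d/2}|\mathsf G|^{-1/2}\sum_{\gamma'}e((\gamma,\gamma'))\psi_{\gamma'}(\tau,z).$$
Substitute this in (9), compare coefficients of the $\psi_{\gamma'}$, and invert the finite Fourier transform. This gives the stated transformation law.

The law under $\tau\mapsto\tau+1$ holds because $m\equiv Q(\gamma)\pmod 1$. There are no constant terms, so $(F_\gamma)$ is a cusp form. ∎

## 7. Hecke correspondences on the open Kuga–Sato variety

Let $\Gamma=\Gamma(N)$ and $Y=\Gamma\backslash\mathbb H$. Let $\mathcal E\to Y$ be the universal curve and put $W=\mathcal E^k$. On $W$, Scholl's projector $\varepsilon$ selects the classes that are odd under each inversion and alternating under $\mathfrak S_k$.

Put $\mathsf M=M_2(\mathbb Z)$. A matrix $\alpha\in\mathsf M$ of positive determinant defines an isogeny $\mathcal E_\tau\to\mathcal E_{\alpha\tau}$. It acts by $\alpha$ on homology, in the bases $(1,-\tau)$ and $(1,-\alpha\tau)$. Pullback along these isogenies defines a right action on
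$$\mathcal C=\varinjlim_{N'}\ (\varepsilon\times\varepsilon)\,CH^{k+1}(W_{N'}\times W),$$
where $W_{N'}$ has level $N'$. The scalar $n$ acts by $n^k$, so the action extends to $\mathrm{GL}_2(\mathbb Q)^+$. On cusp forms, the same pullback is the classical slash action of weight $k+2$.

Let $\mathcal H$ be the Hecke algebra over $\mathbb Q$ of the double cosets $\Gamma\alpha\Gamma$. Applying $t\in\mathcal H$ to the projected diagonal gives its class $[t]\in\mathcal C^\Gamma$. Hecke correspondences are finite over both factors, so composition with them is defined on Chow groups on either side. The kernel of $t\mapsto[t]$ is thus a two-sided ideal. Let $\mathbb T$ be the quotient algebra.

**Proposition 5.** *If $t\in\mathcal H$ annihilates $S_{k+2}(\Gamma)$, then $t=0$ in $\mathbb T$.*

*Proof.* For $\beta\in\mathsf M/N\mathsf M$, let $T(n,\beta)\in\mathbb T$ be the sum of the double cosets of determinant $n$ that are congruent to $\beta$. These elements span $\mathbb T$. Indeed, primitive matrices with given determinant and given residue modulo $N$ form a single double coset, by Hensel's lemma and strong approximation. Put
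$$f_\beta=\sum_{n>0}T(n,\beta)\,q^{n/N}.$$

**Step 1: the $f_\beta$ are cusp forms.** Over $B=Y\times Y$, let $\varpi:\mathcal E\times\mathcal E\to A$ be the quotient by the graph of $\beta$ on $N$-torsion. Let $\mathsf N$ be the saturation of the span of the two elliptic factors. The assumptions of §2 hold with $d=2$.

For $\alpha\in\mathsf M$, let $v_\alpha$ be the mixed Künneth component of the graph of $\alpha$, viewed as a map of real tori. It is linear in $\alpha$, and $v_\alpha^2=-2\det\alpha$. It has type $(1,1)$ exactly when $\alpha$ is holomorphic. In that case its representative of weight 2 is half the difference of the graphs of $\alpha$ and $-\alpha$.

Lift $\beta$ to $\mathsf M$. Let $x_1,x_2$ and $y_1,y_2$ be the homology bases of the two factors. Then $H_1(A_b)$ has the basis $(x_i,\beta x_i)/N$, $y_i$. Projecting $\wedge^2H_1(A_b)$ to its mixed part shows that $\varpi^*$ identifies
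$$\mathsf T^\vee=\{v_\alpha:\alpha\in\mathbb Z\beta+N\mathsf M\},\qquad Q(v_\alpha)=\det\alpha/N^2.$$
The sublattice $N\mathsf M$ is self-dual, so it contains $\mathsf T$. Write $\{\alpha,\alpha'\}=\det(\alpha+\alpha')-\det\alpha-\det\alpha'$. The finite Fourier transform of the indicator function of $\beta+N\mathsf M$ is supported on $N\mathsf M$. Its value at $N\alpha$ is $e(-\{\beta,\alpha\}/N)$.

The operator $(\varepsilon\times\varepsilon)\circ\varpi^*$ kills the three kinds of classes in the definition of harmonicity. For the first kind, the projector selects weight 2 in each variable. The other two kinds pull back to classes supported on loci fixed pointwise by an inversion or a transposition.

So Theorem B applies after composing with any linear functional. It shows that each $f_\beta$ becomes a cusp form of weight $k+2$ for a fixed congruence subgroup. Since $v_{N\alpha}=Nv_\alpha$, rescaling $\tau$ by $N$ gives
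$$f_\beta|J=N^{-2}\sum_{\beta'}e(-\{\beta,\beta'\}/N)\,f_{\beta'},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\tag{10}$$
The dual of $\mathbb T$ embeds in a finite sum of spaces of cusp forms. Hence $\mathbb T$ is finite-dimensional.

Put $T_n=T(n,\operatorname{diag}(1,n))$. Rankin's improvement of Hecke's bound for coefficients of cusp forms [Ra] gives, for any norm on $\mathbb T_{\mathbb C}$,
$$\|T_n\|=o\bigl(n^{(k+2)/2}\bigr).\tag{11}$$

**Step 2: an equivariant cusp form.** Let $\mathrm n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\mathsf e_c=\frac1N\sum_{b\bmod N}e(-cb/N)\,\mathrm n(b)$. Define
$$\Psi=\sum_{n>0}T_n\mathsf e_1\,q^{n/N}=\frac1N\sum_{b,d\bmod N}e(-b/N)\,f_{\left(\begin{smallmatrix}1&b\\0&d\end{smallmatrix}\right)}.$$
We claim that
$$\Psi|t'=t'\Psi\qquad\text{for all }t'\in\mathcal H.\tag{12}$$
The left side uses the action on cusp forms, and the right side uses multiplication in $\mathbb T_{\mathbb C}$.

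For $t'=\mathrm n(1)$, both sides multiply the $n$-th coefficient by $e(n/N)$. For $t'=J$, formula (10) and orthogonality of characters give
$$\Psi|J=\frac1N\sum_{b,d}e(-d/N)\,f_{\left(\begin{smallmatrix}0&b\\1&d\end{smallmatrix}\right)}=J\Psi.$$
So (12) holds for $\mathrm{SL}_2(\mathbb Z)$. In particular $\Psi\in\mathbb T\otimes S_{k+2}(\Gamma)$.

Let $c_n$ denote the coefficient of $q^{n/N}$, and choose $\sigma_a\in\mathrm{SL}_2(\mathbb Z)$ congruent to $\operatorname{diag}(a^{-1},a)$. The classical formulas [Sh, Theorem 3.34 and Proposition 3.36] give
$$T_mT_n=\sum_aa^{k+1}\sigma_aT_{mn/a^2},\qquad c_n(f|T_m)=\sum_aa^{k+1}c_{mn/a^2}(f|\sigma_a).$$
Both sums run over the divisors $a$ of $\gcd(m,n)$ that are prime to $N$. Comparing them proves (12) for $T_m$.

By the elementary divisor theorem, $\mathcal H$ is generated by $\mathrm{SL}_2(\mathbb Z)$, the scalars and the $T_m$. This proves (12).

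**Step 3: conclusion.** If $t$ kills cusp forms, (12) gives $tT_n\mathsf e_1=0$ for all $n$. Since $t$ is rational, Galois conjugation gives $tT_n\mathsf e_c=0$ for every $c$ prime to $N$.

Put $x=[t]\in\mathcal C$ and fix $j\geq1$. For $n\mid N^j$, the coset representatives of $T_n$ are $\mathrm n(bN/n)\operatorname{diag}(1,n)$ with $b$ taken modulo $n$. So the vanishing above reads
$$\sum_{b\bmod nN}e(-cb/N)\;x|\mathrm n(b/n)=0.$$

Decompose $x=\sum_{r\bmod N^{j+1}}x_r$, where $\mathrm n(b)$ acts on $x_r$ by $e(rb/N)$ for $b\in N^{-j}\mathbb Z$. The last display says that $x_r=0$ whenever $r\equiv cn\pmod{nN}$. Thus $x_r=0$ unless $p^j\mid r$ for some prime $p\mid N$.

The operator $\mathrm{av}_n=\frac1n\sum_{b\bmod n}\mathrm n(bN/n)$ projects onto the components with $n\mid r$. Inclusion–exclusion therefore gives
$$\sum_{s\mid N}\mu(s)\,x|\mathrm{av}_{s^j}=0,$$
where $\mu$ is now the Möbius function. Moreover,
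$$x|\mathrm{av}_n=n^{-k-1}\,x|T_n|\operatorname{diag}(n,1).$$
The double coset of $\operatorname{diag}(n,1)$ is $JT_nJ^{-1}$ and has degree $n$. Averaging over $\Gamma$ yields the identity
$$\sum_{s\mid N}\mu(s)\,s^{-j(k+2)}\;t\,T_{s^j}JT_{s^j}J^{-1}=0\qquad\text{in }\mathbb T.$$
The term $s=1$ is $t$. By (11), all other terms tend to zero as $j\to\infty$. Hence $t=0$. ∎

## 8. Compactifications

**Proof of Theorem A.** Extension of scalars from $\mathbb Q$ to $\mathbb C$ is injective on rational Chow groups. Over $\mathbb C$, the variety $W$ of §1 is a disjoint union of copies of the variety of §7. A Hecke correspondence becomes a matrix with entries in $\mathcal H$. By Proposition 5, a Hecke relation therefore restricts to zero on $W\times W$.

It remains to show that restriction
$$\varepsilon\, CH^i(\overline W\times U)\longrightarrow\varepsilon\, CH^i(W\times U)$$
is injective for smooth $U$, and to apply this to each factor in turn.

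Let $C$ be the scheme of cusps. Wildeshaus [Wi, §3], following Scholl, constructs an exact triangle of homological Voevodsky motives
$$M(C)(k+1)[k+1]\to M(W)^\varepsilon\to M(\overline W)^\varepsilon\to M(C)(k+1)[k+2].$$
The kernel of restriction is thus a quotient of the motivic cohomology group $H^{2i-k-2}(C\times U,\mathbb Q(i-k-1))$. This group vanishes, because $k\ge1$ makes the degree larger than twice the twist. ∎

**Proof of the Corollary.** By Theorem A, the image of the Hecke algebra in $\operatorname{End}(\mathcal W)$ acts faithfully on cusp forms. This remains true after extending coefficients.

Scholl's projector $e_f$ lies in the Hecke algebra with coefficients in $\mathbb Q(f)$. The identities $e_f^2=e_f$ and $T_ne_f=a_n(f)e_f$ hold on cusp forms, so they hold modulo rational equivalence. This proves (1).

For (2), apply Theorem A to the idempotent that averages over the given congruence subgroup.

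For (3), put $k=n-1$, and let $\mathsf a$ be the alternating projector of $\mathfrak S_n$. The endomorphisms of the motive in question form the group $(\mathsf a\times\mathsf a)CH^n(\overline{\mathcal M}_{1,n}\times\overline{\mathcal M}_{1,n})$. We may work over $\mathbb C$.

We first show that $\mathsf a\,CH^*(\overline{\mathcal M}_{1,n}\times U)$ injects into $CH^*(\mathcal M_{1,n}\times U)$. There are two kinds of boundary strata.

- The $n$-gons with one marking on each component are closed points. They are all rationally equivalent, since they lie in the image of $\overline{\mathcal M}_{0,n+2}$. So $\mathsf a$ kills the classes supported over them.
- Every other stratum has a genus zero component carrying two markings. It is thus a finite quotient of a product $\mathcal M_{0,m}\times\Sigma$. Since $\mathcal M_{0,m}$ is open in affine space, all Chow classes of $\mathcal M_{0,m}\times\Sigma\times U$ come from $\Sigma\times U$. The transposition of the two markings acts trivially on them, so $\mathsf a$ kills them.

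Removing the strata in order of increasing dimension and using the localization sequence proves injectivity.

Now $\mathcal M_{1,n}$ is open in the stack $\mathcal E^k$ of level one. The action of $\mathfrak S_n$ extends to $\mathcal E^k$ by group automorphisms. We claim that $\mathsf a=\mathsf a\varepsilon$ on $CH^*(\mathcal E^k\times U)$.

Each elliptic factor has weights $0,1,2$. The projector onto weight 0 in the $i$-th factor factors through restriction to the locus $\{x_i=0\}$. Classes of weight 2 in that factor are supported on this locus. The locus is fixed pointwise by a transposition in $\mathfrak S_n$.

So $\mathsf a$ kills every multiweight containing a 2, and its image involves no multiweight containing a 0. Since $\mathsf a$ preserves total weight, it also kills every class of total weight less than $k$. It therefore kills all multiweights except $(1,\dots,1)$. As it is alternating under $\mathfrak S_k$, the claim follows.

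Finally, the pullback to level 3 of a Hecke relation of level one kills $S_{k+2}(\Gamma(3))$, because it factors through the trace. By Proposition 5, its projection under $\varepsilon\times\varepsilon$ vanishes. Hence so does its projection under $\mathsf a\times\mathsf a$. Restricting to $\mathcal M_{1,n}\times\mathcal M_{1,n}$ and using the injectivity above in each factor proves (3). ∎
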